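\documentclass{amsproc}
\usepackage{amssymb}

\DeclareMathOperator{\tww}{tww}
\DeclareMathOperator{\scol}{scol}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Twin-width of graphs with polynomial expansion]{Twin-width of graphs with polynomial expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Twin-width, polynomial expansion, sublinear separator, sparse graph, Morse theory}

\begin{abstract}
We construct a class of graphs with polynomial expansion, and hence with strongly sublinear separators, whose twin-width is unbounded. This answers a question of Bonnet, Geniet, Kim, Thomass\'e, and Watrigant. The obstruction is topological: in every finite cover of the $k$-dimensional cube by small closed sets, some set meets $\exp(\Omega(\sqrt{k}))$ others.
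\end{abstract}

\maketitle

\section{Introduction}

\subsection{Twin-width and expansion}

Laso\'n and Sulkowska \cite{LaSu23} showed that minor-free graphs of sublinear maximum degree split into nearly perfect communities, in the sense that their modularity tends to $1$. The communities are found by cutting repeatedly along small separators. Minor-free graphs also have a hierarchical structure. Their vertices can be merged into ever larger groups so that, at every moment, each group interacts nontrivially with only boundedly many others. We ask whether this too is a consequence of small separators.

The quality of such a hierarchy is measured by twin-width, a parameter due to Bonnet, Kim, Thomass\'e, and Watrigant. All graphs below are finite and simple. Two disjoint sets of vertices $P,P'$ are \emph{adjacent} if some edge joins them. They are \emph{mixed} if some, but not all, pairs in $P\times P'$ are edges.

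\begin{definition}[Twin-width, \cite{TW1}]
A contraction sequence of $G$ is a sequence of partitions of $V(G)$ that starts with singletons, ends with one part, and merges two parts in each step. The twin-width $\tww(G)$ is the least $w$ such that, in some contraction sequence, every part of every partition is mixed with at most $w$ other parts.
\end{definition}

The existence of small separators is governed by shallow minors. A \emph{depth-$r$ minor} of $G$ is obtained from a subgraph of $G$ by contracting disjoint connected subgraphs of radius at most $r$, called \emph{branch sets}.

\begin{definition}[Polynomial expansion, \cite{NeOs12}]
Let $\nabla_r(G)$ be the maximum of $|E(H)|/|V(H)|$ over all depth-$r$ minors $H$ of $G$. A class has expansion at most $f$ if $\nabla_r(G)\leq f(r)$ for all its members $G$ and all $r\geq0$. It has polynomial expansion if $f$ can be chosen to be a polynomial.
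\end{definition}

A constant $f$ corresponds to excluding a minor. By a theorem of Dvo\v{r}\'ak and Norin \cite{DvNo16}, a class closed under subgraphs has polynomial expansion if and only if it has \emph{strongly sublinear separators}. The latter means that, for some $\delta>0$, its $n$-vertex members have balanced separators of size $O(n^{1-\delta})$.

\subsection{Related work}

Every class excluding a minor has bounded twin-width \cite{TW1}. In the other direction, a class of bounded twin-width that excludes a complete bipartite subgraph has expansion bounded by some function \cite{TW2}. Polynomial expansion lies between these two levels of the sparsity hierarchy. Bonnet, Geniet, Kim, Thomass\'e, and Watrigant raised the problem of comparing it with twin-width.

\begin{question}[\cite{TW2}]\label{que:main}
Does every class with polynomial expansion have bounded twin-width?
\end{question}

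Counting suggests a positive answer. A class is \emph{small} if it has at most $n!\,2^{O(n)}$ labelled members on $n$ vertices. Classes of bounded twin-width are small \cite{TW2}. So are classes of polynomial expansion, and even those of expansion $\exp(O(r^{1/3-\delta}))$ \cite{DvNo10}. Question \ref{que:main} is therefore a special case of the \emph{small conjecture} from \cite{TW2}, according to which every small hereditary class has bounded twin-width.

The small conjecture was refuted by Bonnet, Geniet, Tessera, and Thomass\'e \cite{TW7}, and further counterexamples appear in \cite{BDSZZ24}. These works find graphs of large twin-width by counting, inside a family that is not small. Such a family cannot have polynomial expansion, and Question \ref{que:main} was left open. Counting does give unbounded twin-width for expansion $\exp(O(\sqrt{r\log r}))$, since some classes with this expansion are not small \cite{DvNo10}.

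\subsection{Our results}

The answer to Question \ref{que:main} is negative.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is a class of graphs with expansion $O(r^{2+\varepsilon})$ and with unbounded twin-width.
\end{theorem}

The graphs are given explicitly. Their subgraphs form a class with strongly sublinear separators, which is thus an explicit counterexample to the small conjecture. First-order transductions preserve bounded twin-width \cite{TW1}, so this class is not a transduction of any minor-free class, nor of grids of any fixed dimension.

In place of counting we use a topological obstruction. Lebesgue's covering theorem says that in a cover of the $k$-dimensional cube by small closed sets some $k+1$ sets have a common point. We show that some set must meet far more than $k$ others. Distances in $\mathbb{R}^k$ are always taken in the maximum norm.

\begin{theorem}\label{thm:cover}
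Let $k\geq2$. Suppose that $[0,1]^k$ is covered by a finite indexed family of closed sets of diameter at most $\frac1{13}$, each of which meets at most $D$ others. Then
\[
\sqrt{k-1}\leq24\ln(2D).
\]
\end{theorem}

\begin{corollary}\label{cor:torus}
For $k\geq2$, every triangulation of the $k$-dimensional torus has a vertex of degree at least $\frac12\exp(\sqrt{k-1}/24)$.
\end{corollary}

For comparison, the classical lower bound on the number of vertices in a triangulation of the torus or of the real projective space is quadratic in $k$ \cite{ArMa91}. There are triangulations with $2^{k+1}-1$ vertices for the former \cite{KuLa88} and with $\exp(O(\sqrt k\log k))$ vertices for the latter \cite{AAK22}. We recall a recent announcement, by Frick and coauthors, of a lower bound $\exp(\Omega(\sqrt k))$ on the number of vertices for the projective space. We were not able to consult it, and we claim no priority for bounds on the number of vertices. Our application needs a bound on the degree, however many sets there are.

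Theorem \ref{thm:main} combines Theorem \ref{thm:cover} with tilings of the cube by very thin bricks, whose intersection graphs have expansion only $O(kr)$. Replacing each edge by a path of length $R$, where $k\approx R^{2+\varepsilon}$, makes the bound on the expansion independent of $k$. Bounded twin-width would then yield a cover with $D=2^{O(R)}$, which Theorem \ref{thm:cover} forbids.

Several ideas are borrowed. Restricting homology by bounding Morse indices is the method of Andreotti and Frankel \cite{AnFr59}. Staggered bricks go back to Lebesgue. Ordering comparable shapes by size to bound colouring numbers is done in \cite{DMN21}, with bounds exponential in the dimension. The greedy merging in Proposition \ref{prop:partition} follows Guillemot and Marx \cite{GuMa14} and \cite{TW1,TW2}.

\section{Proof}

Besides basic homology and Sard's theorem, we rely on two known results. The first is the fundamental theorem of Morse theory. A smooth function is a \emph{Morse function} if its Hessian is nondegenerate at each critical point. The \emph{index} of such a point is the largest dimension of a subspace on which the Hessian is negative definite.

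\begin{theorem}[\cite{Mi63}, Theorem 3.5 and the remark after it]\label{thm:morse}
Let $f$ be a Morse function on a manifold without boundary, and suppose that all sets $\{f\leq c\}$ are compact. If $c$ is a regular value, then $\{f\leq c\}$ is homotopy equivalent to a CW complex with one $i$-cell for each critical point of index $i$ in $\{f\leq c\}$.
\end{theorem}

The second is the Marcus--Tardos theorem, in the form used in \cite{TW1}.

\begin{theorem}[\cite{MaTa04}]\label{thm:MT}
For every $t$ there is $c_t>0$ with the following property. If an $N\times N$ zero-one matrix has at least $c_tN$ ones, then its rows and its columns can each be partitioned into $t$ intervals so that all $t^2$ blocks contain a one.
\end{theorem}

We will bound expansion through the colouring numbers of Kierstead and Yang \cite{KiYa03}. Given a linear order $\prec$ on $V(G)$, a vertex $u\preceq v$ is \emph{$r$-reachable} from $v$ if some path of length at most $r$ joins $v$ to $u$ and has all its inner vertices greater than $v$. The \emph{strong colouring number} $\scol_r(G)$ is the least $s$ such that, in some order, at most $s$ vertices are $r$-reachable from each vertex. The next inequality is well known, see \cite{EsRa18}.

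\begin{remark}\label{rem:scol}
Every graph satisfies $\nabla_r(G)\leq\scol_{4r+1}(G)$.
\end{remark}

\begin{proof}
Fix an optimal order and a depth-$r$ minor $H$. Let $A$ be the branch set whose least vertex $v$ is the greatest. If $A'$ is a neighbour of $A$ in $H$, then a path of length at most $4r+1$ inside $A\cup A'$ leads from $v$ to the least vertex of $A'$. Its first vertex smaller than $v$ lies in $A'$ and is $(4r+1)$-reachable from $v$. So $H$ has a vertex of degree at most $\scol_{4r+1}(G)$. The same holds for each subgraph of $H$, which gives the inequality.
\end{proof}

To prove Theorem \ref{thm:cover} we map the boundary of the cube into a space of probability distributions on the members of the cover. This space is a sublevel set of a function of the form ``mean distance minus entropy''. The entropy term leaves the Hessian only $O(\ln^2(2D))$ negative directions.

\begin{proof}[Proof of Theorem \ref{thm:cover}]
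Let $S$ be the boundary of the cube and let $z_*$ be its centre. Every point of $S$ is at distance $\frac12$ from $z_*$. Let $(F_x)_{x\in X}$ be the nonempty intersections of members of the cover with $S$, and let $H$ be their intersection graph. Since $S$ is connected, so is $H$. Clearly $|X|\geq2$, and thus $D\geq1$. Write $d(x,y)$ for the distance in $H$ and put $L=\ln(2D)$. Choose a point $z_x\in F_x$ for each $x$, and note that $\|z_x-z_y\|\leq\frac2{13}d(x,y)$.

For a probability distribution $\nu$ on $X$ define
\[
\rho(\nu)=\sum_{x,y\in X}d(x,y)\nu_x\nu_y,\qquad b(\nu)=\sum_{x\in X}\nu_xz_x.
\]
By averaging, there is a vertex $o=o(\nu)$ such that
\begin{equation}\label{eq:centre}
\sum_x\nu_xd(o,x)\leq\rho(\nu).
\end{equation}
Let $\Sigma$ be the open simplex of distributions with all coordinates positive.

\emph{Step 1: a map from $S$ to $\Sigma$.}
Take $0<\theta<\frac1{13}$ such that any two disjoint sets $F_x,F_y$ are more than $2\theta$ apart. For $z\in S$ let $\mu(z)$ be the distribution whose value at $x$ is proportional to $\max\{0,\theta-\dist(z,F_x)\}$. It depends continuously on $z$. Its support is a clique of $H$, and $\|z_x-z\|\leq\frac2{13}$ for each $x$ in the support. Hence
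\begin{equation}\label{eq:mu}
\rho(\mu(z))<1\quad\text{and}\quad\|b(\mu(z))-z\|<\tfrac12\qquad\text{for all }z\in S.
\end{equation}
As $S$ is compact, these inequalities survive mixing $\mu(z)$ with a small fixed proportion of the uniform distribution. So we may assume that $\mu$ is a continuous map from $S$ to $\Sigma$ satisfying \eqref{eq:mu}.

\emph{Step 2: a Morse function.}
On $\Sigma$ consider
\[
g(\nu)=2L\rho(\nu)+\sum_x\nu_x\ln\nu_x.
\]
By \eqref{eq:mu} we have $g<2L$ on the compact set $\mu(S)$. At most $D^j$ vertices are at distance $j$ from $o=o(\nu)$, so concavity of the logarithm gives
\[
\sum_x\nu_x\ln\frac{e^{-Ld(o,x)}}{\nu_x}\leq\ln\sum_xe^{-Ld(o,x)}\leq\ln\sum_{j\geq0}2^{-j}=\ln2\leq L.
\]
Together with \eqref{eq:centre} this yields $\sum_x\nu_x\ln\nu_x\geq-L\rho(\nu)-L$, that is,
\begin{equation}\label{eq:g}
g(\nu)\geq L(\rho(\nu)-1).
\end{equation}
For positive numbers $\eta$ and $a_x$, $x\in X$, let
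\[
f(\nu)=g(\nu)-\eta\sum_x\ln\nu_x+\sum_xa_x\nu_x.
\]
Then $f\geq g$. Moreover $f$ tends to infinity at the boundary of $\Sigma$, so its sublevel sets are compact. For fixed $\eta$, Sard's theorem applied to the gradient shows that $f$ is a Morse function for almost every vector $(a_x)$. We can therefore choose $\eta$ and $(a_x)$ so that $f$ is a Morse function and still $f<2L$ on $\mu(S)$.

Pick a regular value $c$ of $f$ with $\max_{\mu(S)}f<c<2L$, and put $Y=\{\nu\in\Sigma:f(\nu)\leq c\}$. Then $\mu(S)\subseteq Y$, and by \eqref{eq:g}
\begin{equation}\label{eq:rho}
\rho(\nu)\leq3\qquad\text{for all }\nu\in Y.
\end{equation}

\emph{Step 3: a critical point of index $k-1$.}
If $\nu\in Y$, then \eqref{eq:centre} and \eqref{eq:rho} give $\|b(\nu)-z_o\|\leq\frac6{13}<\frac12$. Since $z_o\in S$, we get $b(\nu)\neq z_*$. Thus we have continuous maps
\[
S\xrightarrow{\ \mu\ }Y\xrightarrow{\ b\ }\mathbb{R}^k\setminus\{z_*\}.
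\]
By \eqref{eq:mu} the segment from $z$ to $b(\mu(z))$ avoids $z_*$. The composition is therefore homotopic to the inclusion of $S$, which is nonzero on homology in degree $k-1$. It follows that $H_{k-1}(Y;\mathbb{Z})\neq0$. By Theorem \ref{thm:morse}, $f$ has a critical point $\nu\in Y$ of index $k-1$.

\emph{Step 4: a bound on the index.}
Let $o=o(\nu)$ and
\[
K(x,y)=d(o,x)+d(o,y)-d(x,y).
\]
The triangle inequality gives $0\leq K(x,y)\leq2\min\{d(o,x),d(o,y)\}$. Hence the symmetric matrix $M$ with entries $M_{xy}=\sqrt{\nu_x\nu_y}\,K(x,y)$ satisfies
\begin{equation}\label{eq:frob}
\sum_{x,y}M_{xy}^2\leq4\sum_{x,y}\nu_x\nu_yd(o,x)d(o,y)\leq4\rho(\nu)^2\leq36.
\end{equation}
A tangent vector $h$ of $\Sigma$ has $\sum_xh_x=0$, so $\sum_{x,y}d(x,y)h_xh_y=-\sum_{x,y}K(x,y)h_xh_y$. Writing $h_x=\sqrt{\nu_x}\,u_x$, we find that the Hessian of $f$ at $\nu$ takes on $h$ the value
\[
4L\sum_{x,y}d(x,y)h_xh_y+\sum_x\frac{h_x^2}{\nu_x}+\eta\sum_x\frac{h_x^2}{\nu_x^2}\ \geq\ u^{T}u-4L\,u^{T}Mu.
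\]
The left side is negative definite on a subspace of dimension $k-1$. By the min-max principle, $M$ has at least $k-1$ eigenvalues greater than $\frac1{4L}$. The sum of the squares of all eigenvalues is at most $36$ by \eqref{eq:frob}. Thus $k-1\leq36(4L)^2=(24L)^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torus}]
Lift the triangulation to a periodic triangulation of $\mathbb{R}^k$. This preserves vertex degrees. For a vertex $x$ let $F_x$ be the set of points at which the barycentric coordinate of $x$ is a largest one. These closed sets have uniformly bounded diameters and form a locally finite cover. Two of them meet only if their vertices are adjacent. Restrict the cover to a large cube, rescale, and apply Theorem \ref{thm:cover}.
\end{proof}

Next we build sparse graphs that retain the topology of the cube. Fix $k\geq2$. Let $p_1=13$, and let $p_{n+1}$ be the least prime greater than $p_n^2$. We define \emph{words} of levels $0,1,\dots,k$ and assign a closed box $Q(a)$ to each word $a$.

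The words of level $0$ are the integers $j\geq0$, and $Q(j)=[0,1]^k$ for all of them. Suppose that level $i-1$ has been defined. List its words in the lexicographic order $\prec$, in which each word has finitely many predecessors. If $a$ is the $n$th word on the list, put $p(a)=p_n$. The \emph{children} of $a$ are the words $(a,s)$ of level $i$, where $0\leq s<p(a)$, and
\[
Q(a,s)=\Bigl\{z\in Q(a):\ \frac{s}{p(a)}\leq z_i\leq\frac{s+1}{p(a)}\Bigr\}.
\]
We call the numbers $s/p(a)$ with $0<s<p(a)$ the \emph{cuts} of $a$.

Words of level $k$ are called \emph{bricks}. The bricks with first letter $j$ form the \emph{wall} $W_j$. Each wall is finite, and its boxes cover the cube and have diameter at most $\frac1{13}$. Let $B_k$ be the graph with vertex set
\[
W_0\cup W_1\cup\dots\cup W_m,\qquad m=4|W_0|+3.
\]
Two distinct bricks are adjacent in $B_k$ if their boxes intersect and, in addition, they lie in the same wall or one of them lies in $W_0$.

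\begin{proposition}\label{prop:bricks}
The strong colouring numbers of $B_k$ are linear both in the radius and in the dimension.

That is, $\scol_r(B_k)\leq4kr+2$ for every $r\geq0$.
\end{proposition}

\begin{proof}
We use the order $\prec$ and may assume that $r\geq1$. Fix a brick $v\in W_j$. Let $v_i$ be its prefix of level $i$, and put $q_i=p(v_{i-1})$. The $i$th side of $Q(v)$ has length $1/q_i$. If $v'\succeq v$, then each prefix of $v'$ is at least the corresponding prefix of $v$. So the $i$th side of $Q(v')$ has length at most $1/q_i$.

Consequently, the box of every brick $r$-reachable from $v$ meets the box $Z=I_1\times\dots\times I_k$ that is concentric with $Q(v)$ and has sides of length $|I_i|=(2r-1)/q_i$. Such a brick also belongs to $W_0\cup W_j$. This is clear if $j=0$. If $j\geq1$, then a path from $v$ can leave $W_j$ only by entering $W_0$, and all of $W_0$ precedes $v$.

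Let $A_i$ be the set of words $a\preceq v_i$ of level $i$ that have first letter $0$ or $j$ and satisfy $Q(a)\cap Z\neq\emptyset$. All bricks $r$-reachable from $v$ are in $A_k$, and $|A_0|\leq2$. Every word in $A_i$ is a child of a word in $A_{i-1}$. The number of children of $a\in A_{i-1}$ whose boxes meet $Z$ is at most one plus the number of cuts of $a$ in $I_i$.

The cuts of $v_{i-1}$ are at least $1/q_i$ apart, so at most $2r$ of them lie in $I_i$. The remaining words of $A_{i-1}$ have distinct primes, all smaller than $\sqrt{q_i}$. Their cuts are therefore distinct fractions, any two of which differ by more than $1/q_i$. So these words together have at most $2r$ cuts in $I_i$. We conclude that $|A_i|\leq|A_{i-1}|+4r$, and hence $|A_k|\leq4kr+2$.
\end{proof}

The following is the only consequence of bounded twin-width that we need.

\begin{proposition}\label{prop:partition}
In a graph of bounded twin-width with no $4$-cycle, prescribed vertices can be isolated by a partition with few parts in which only singletons have many neighbours.

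That is, for every $w$ there is $C=C(w)$ with the following property. Let $G$ be a graph with no cycle of length $4$ and with $\tww(G)\leq w$, and let $U\subseteq V(G)$. Then $V(G)$ has a partition into at most $4|U|+2$ parts such that
\begin{enumerate}
\item[(i)] each vertex of $U$ forms a part by itself, and
\item[(ii)] each part with at least two vertices is adjacent to at most $C$ other parts.
\end{enumerate}
\end{proposition}

\begin{proof}
Take a contraction sequence witnessing $\tww(G)\leq w$. Order $V(G)$ as the leaves of its tree of merges, so that every part in the sequence is an interval. Put $t=3w+10$.

We claim that there are no two partitions $I_1,\dots,I_t$ and $J_1,\dots,J_t$ of $V(G)$ into intervals such that, for all $i$ and $j$, some edge has one end in $I_i$ and the other in $J_j$. Suppose that there are. Consider the first moment in the sequence at which some part $P$ contains two intervals from the same one of these partitions, say from the first. Just before that moment every part meets at most three of the intervals $J_j$. So now $P$ meets at most six of them, and every other part meets at most three.

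Since $|P|\geq2$ and $G$ has no $4$-cycle, at most one vertex is adjacent to all vertices of $P$. Thus $P$ is adjacent to at most $w+1$ other parts. Every $J_j$ contains a neighbour of a vertex of $P$. It follows that $t\leq6+3(w+1)$, a contradiction.

Now consider any partition of $V(G)$ into $N$ intervals. Call the number of parts adjacent to a given part its \emph{degree}. Apply Theorem \ref{thm:MT} to the adjacency matrix of the parts. By the claim, the sum of the degrees is less than $c_tN$.

Put $C=4c_t$. The partition into singletons satisfies (i) and (ii). Among the partitions into intervals satisfying (i) and (ii), choose one with the least number $N$ of parts. Form $\lfloor N/2\rfloor$ disjoint pairs of consecutive parts. At least $\lfloor N/2\rfloor-|U|$ of these pairs avoid $U$. Merging two parts does not increase the degree of any other part. By minimality, the two degrees in each pair avoiding $U$ thus add up to more than $C$. Hence
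\[
4c_t(\lfloor N/2\rfloor-|U|)\leq c_tN,
\]
which gives $N\leq4|U|+2$.
\end{proof}

\begin{remark}
A tiling by equal cubes has $D=3^k-1$. We do not know whether the true lower bound on $D$ in Theorem \ref{thm:cover} is exponential in $k$. If it is, the argument below gives expansion $O(r^{1+\varepsilon})$. We also do not know whether linear expansion implies bounded twin-width.
\end{remark}

{
\renewcommand{\thetheorem}{\ref{thm:main}}
\begin{theorem}
Fix $\varepsilon>0$. For an integer $R\geq2$ put $k=\lceil R^{2+\varepsilon}\rceil$, and let $G_R$ be obtained from $B_k$ by replacing every edge with a path of length $R$. Then
\[
\nabla_r(G_R)\leq8(4r+1)^{2+\varepsilon}+3
\]
for all $R\geq2$ and $r\geq0$, while $\tww(G_R)\to\infty$ as $R\to\infty$.
\end{theorem}
\addtocounter{theorem}{-1}
}

\begin{proof}
We first bound the expansion. Order the bricks as in Proposition \ref{prop:bricks} and put all subdividing vertices after them. From a subdividing vertex at most three vertices are reachable: itself and one in each direction along its path. From a brick only bricks are reachable, and $r$-reachability in $G_R$ implies $\lfloor r/R\rfloor$-reachability in $B_k$. Thus
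\[
\scol_r(G_R)\leq4k\lfloor r/R\rfloor+3.
\]
The first summand vanishes for $r<R$. For $r\geq R$ it is at most $8R^{1+\varepsilon}r\leq8r^{2+\varepsilon}$. The bound on $\nabla_r(G_R)$ follows from Remark \ref{rem:scol}.

Now fix $w$ and suppose that $\tww(G_R)\leq w$. We show that $R$ is bounded in terms of $w$ and $\varepsilon$. The graph $G_R$ has girth at least $6$. So Proposition \ref{prop:partition}, applied with $U=W_0$, gives a partition $\mathcal{P}$ with at most $4|W_0|+2<m$ parts and with the constant $C=C(w)$.

For $1\leq j\leq m$ let $V_j$ consist of $W_j$ and of the vertices subdividing edges with an end in $W_j$. These $m$ sets are pairwise disjoint. We can therefore fix $j$ such that no vertex of $V_j$ forms a part by itself. Every part that meets $V_j$ is then adjacent to at most $C$ other parts.

For $P\in\mathcal{P}$ and $u\in W_0$ define
\[
F_{P,u}=Q(u)\cap\bigcup_{v\in P\cap W_j}Q(v).
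\]
These sets are closed and have diameter at most $\frac1{13}$. They cover $[0,1]^k$, because the boxes of $W_0$ cover it and so do the boxes of $W_j$.

Suppose that $F_{P,u}$ meets $F_{P',u'}$. Then there are bricks $v\in P\cap W_j$ and $v'\in P'\cap W_j$ such that $Q(v)$, $Q(v')$, and $Q(u')$ have a common point. In $B_k$, the brick $v'$ is equal or adjacent to $v$, and it is adjacent to $u'$. The corresponding paths in $G_R$ lie in $V_j\cup\{u'\}$. Following them, we obtain a sequence of parts
\[
P=P_0,\ P_1,\ \dots,\ P_R=P',\ P_{R+1},\ \dots,\ P_{2R}=\{u'\}.
\]
Consecutive terms are equal or adjacent, and all terms except the last meet $V_j$. For a given $P$ there are at most $(C+1)^{2R}$ such sequences, and each of them determines the pair $(P',u')$.

Thus every member of the cover meets at most $(C+1)^{2R}$ others, and Theorem \ref{thm:cover} gives
\[
\sqrt{R^{2+\varepsilon}-1}\leq\sqrt{k-1}\leq24\bigl(\ln2+2R\ln(C+1)\bigr).
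\]
Since $C$ depends only on $w$, this fails for all sufficiently large $R$.
\end{proof}

\end{document}
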